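\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\n{\nabla}
\def\e{\varepsilon}
\def\cH{\mathcal H}
\def\cT{\mathcal T}
\def\cE{\mathcal E}
\def\cW{\mathcal W}
\def\cR{\mathcal R}
\def\RCD{\mathrm{RCD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle_x}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Limit interfaces under a lower Ricci bound]{Limit interfaces of the Allen--Cahn energy under a lower Ricci curvature bound}
\author{Claude}
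\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study phase fields with bounded Allen--Cahn energy and bounded diffuse Willmore energy on a Gromov--Hausdorff convergent sequence of spaces with Ricci curvature bounded below and dimension bounded above. Collapsing is allowed. We prove equipartition of energy, and show that on the regular set of the limit space the energy converges to a rectifiable hypersurface with integer multiplicity, odd exactly on the phase boundary. For noncollapsed limits, rectifiability and integrality hold on the whole space, including its boundary. Limits of solutions satisfy the Laplacian comparison of a minimal hypersurface. The proofs use no monotonicity formula. They combine a gradient estimate of Modica type with a sharp dimension-free inequality for the potential generated by the energy density.
\end{abstract}

\section{Introduction}

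Let $(X_k,d_k,m_k)$ be compact $\RCD(K,N)$ spaces, $N<\infty$, with $m_k(X_k)=1$, converging in the measured Gromov--Hausdorff sense to a compact space $(X,d,m)$ which is not a point. The reader may think of closed manifolds of dimension at most $N$ with $Ric\geq K$ and normalised volume; the results are new in that case too. For $\e>0$ and a function $u$ we put
\begin{equation}\label{eq-ef}
e=\frac{\e}{2}|\n u|^2+\frac{W(u)}{\e},\qquad f=\e\Delta u-\frac{W'(u)}{\e},\qquad W(u)=\frac12(1-u^2)^2.
\end{equation}
Thus $f=0$ is the Allen--Cahn equation and $\int f^2/\e$ is the diffuse Willmore energy. A one-dimensional layer has energy $\sigma=4/3$. We write $\cR\subset X$ for the regular set, where the tangent cone is Euclidean, $\cH$ for the codimension-one Hausdorff measure of $X$, and $\Per_E$ and $\partial^*E$ for the perimeter measure and essential boundary of a set $E$. The main result is as follows.

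\begin{thm}\label{thm1}
Let $\e_k\to0$ and let $u_k\in D(\Delta)$ be functions on $X_k$ with $|u_k|\leq1$ and
\begin{equation}\label{eq-bound}
\sup_k\int_{X_k}\Big(e_k+\frac{f_k^2}{\e_k}\Big)dm_k<\infty.
\end{equation}
Then along a subsequence $u_k\to2\chi_E-1$ in $L^1$ for a set $E$ of finite perimeter, $e_km_k$ converges weakly to a measure $\mu$ on $X$, and the following hold.
\begin{enumerate}
\item[(i)] $\displaystyle\int_{X_k}\Big|\frac{\e_k}{2}|\n u_k|^2-\frac{W(u_k)}{\e_k}\Big|\,dm_k\to0$.
\item[(ii)] $\mu\ll\cH$, and $\mu$ is concentrated on a countable union of sets of finite $\cH$-measure.
\item[(iii)] There are sets of finite perimeter $E_i$, disjoint Borel sets $\Gamma_i\subset\partial^*E_i$ and positive integers $\theta_i$ such that
\[
\mu|_{\cR}=\sigma\sum_i\theta_i\Per_{E_i}|_{\Gamma_i}.
\]
Up to $\cH$-null sets, $\partial^*E$ is the union of the $\Gamma_i$ with $\theta_i$ odd.
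\item[(iv)] If $X$ is noncollapsed, that is $m=c\,\cH^N$, then
\[
\mu=c\,\sigma\,\theta\,\cH^{N-1}|_\Gamma
\]
on all of $X$, with $\Gamma$ countably $(N-1)$-rectifiable and $\theta$ integer valued.
\end{enumerate}
\end{thm}

The sets $\Gamma_i$ are countably $(n-1)$-rectifiable by \cite{BPS1,BPS2}, where $n$ is the essential dimension of $X$. Since the Willmore term is the dissipation rate of the gradient flow, we obtain a parabolic statement which needs no preparation of the initial data.

\begin{corr}\label{corr1}
Let $u_k:X_k\times[0,\infty)\to[-1,1]$ solve $\partial_\tau u=\Delta u-\e_k^{-2}W'(u)$, with $\e_k\to0$ and bounded initial energies. Along a subsequence, $u_k(\cdot,\tau)$ and its energy measure converge for every $\tau\geq0$. For almost every $\tau$ the limits satisfy {\rm(ii)--(iv)} of Theorem \ref{thm1}.
\end{corr}

Results of this kind go back to Modica's estimate $\frac\e2|\n u|^2\leq W(u)/\e$ for bounded entire solutions \cite{Mod85}. That estimate yields a monotonicity formula for the energy, from which rectifiability and integrality of the limit were derived by Hutchinson and Tonegawa \cite{HT00} for the elliptic equation, and by Ilmanen \cite{Ilm93} and Tonegawa \cite{Ton03} for the flow. Under the hypothesis \eqref{eq-bound}, the Euclidean theorem is due to R\"oger and Sch\"atzle \cite{RS06} in dimensions two and three, and to Freguglia and Inversi \cite{FI26} in all dimensions. The elliptic theory carries over to a fixed smooth manifold, where it underlies the min-max construction of Guaraco \cite{Gua18}.

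Modica's estimate itself needs much less geometry. It holds under nonnegative Ricci curvature \cite{FV11}, and Andrews and Xiong \cite{AX19} showed by a two-point argument that it belongs to a family of sharp gradient bounds involving only the dimension and a lower Ricci bound. One may ask whether the same is true of its main consequence, the convergence to integral hypersurfaces. The classical proof does not decide this, because its monotonicity formula uses a lower bound for the Hessian of the distance, and hence an upper sectional curvature bound and the injectivity radius. Under Ricci bounds alone, the closest results that we know concern sharp interfaces which minimise area: see Ding \cite{Din21} and Mondino and Semola \cite{MS21}.

Our argument studies the solution $V$ of $V-\Delta V=e$. For a nonconstant solution $u$ on a closed manifold with $Ric\geq0$, and with $T=\e\n u\otimes\n u$, the basic inequality reads
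\begin{equation}\label{eq-model}
\int\Big(V\Big|\n^2\log V+\frac TV\Big|^2+\frac{e^2-|T|^2}{V}+\frac{3e+V}{2}|\n\log V|^2\Big)\leq\int e .
\end{equation}
Equality holds for one-dimensional solutions on a product with a circle. Each term has a role. The second is nonnegative precisely by Modica's estimate. It is a priori of size $\e^{-2}$ on a layer of width $\e$, so bounding it forces equipartition. The first says that $\n^2V=-T$ up to a square-integrable error. Hence $\n V$ changes by $\sigma$ across each layer, and counts the layers. The constants in the third term leave no room for a tangential component of $\n V$ in a flat limit, and this gives integrality. At no point are individual layers written as graphs.

For solutions we obtain more.

\begin{thm}\label{thm2}
In Theorem \ref{thm1}, suppose that $f_k=0$ and that the $u_k$ are nonconstant. Then $\Sigma=\spt\mu$ is nonempty, $\{u_k=0\}\to\Sigma$ in the Hausdorff sense, and $\e_k|\artanh u_k|$ converges uniformly to the distance $d_\Sigma$ from $\Sigma$. Moreover, with $\kappa=\max\{-K,0\}$,
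\[
\Delta d_\Sigma\leq\kappa\, d_\Sigma\, m+\frac2\sigma\,\mu
\]
in the weak sense on $X$.
\end{thm}

Away from $\Sigma$ this is a Laplacian comparison of the type that expresses minimality in nonsmooth spaces \cite{MS21}.

\begin{rem}
The measure $\mu$ can charge $X\setminus\cR$: consider a layer at distance $\sqrt\e$ from an endpoint of an interval. Part (iv) covers this phenomenon. For collapsed limits we prove only (ii) about $\mu|_{X\setminus\cR}$. We treat only the standard potential $W$, and we do not construct a first variation for the limit interface. In particular Corollary \ref{corr1} does not assert a law of motion.
\end{rem}

Several ingredients have familiar ancestors. Inequality \eqref{eq-model} is a diffuse relative of the use of Reilly's formula on the two sides of a minimal hypersurface \cite{CW83}, combined with the Bakry--\'Emery computation for the Fisher information \cite{BE85}. Testing a divergence-free tensor against the Hessian of an auxiliary potential is also the mechanism in \cite{Ser18}. The variable $\e\artanh u$ and the estimate of the energy near the wells are standard \cite{Ilm93,HT00}.

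Section \ref{sec2} collects the background and the notation. Sections \ref{sec3} and \ref{sec4} contain the two basic estimates. In Section \ref{sec5} we prove equipartition and describe $\n V$ inside the layers. Rectifiability is proved in Section \ref{sec6}. Section \ref{sec7} treats integrality and completes the proofs of Theorem \ref{thm1} and Corollary \ref{corr1}. Theorem \ref{thm2} is proved in Section \ref{sec8}.

\section{Preliminaries}\label{sec2}

\subsection{Calculus under a lower Ricci bound}

Let $X$ be a compact $\RCD(-\kappa,N)$ space, $\kappa\geq0$. Integrals are taken with respect to $m$ unless another measure is shown. Let $\cT$ be the class of Lipschitz functions $\phi\in D(\Delta)$ with $\Delta\phi\in H^{1,2}\cap L^\infty$. We use the following facts from \cite{Sav14,Gig18}. The class $\cT$ is an algebra, closed under composition with smooth functions, and its members have Hessians in $L^2$. For $\phi,\psi\in\cT$ the function $\ip{\n\phi}{\n\psi}$ lies in $H^{1,2}$ and has gradient $\n^2\phi\,\n\psi+\n^2\psi\,\n\phi$. For $0\leq\chi\in H^{1,2}\cap L^\infty$ we have Bochner's inequality
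\begin{equation}\label{eq-Bochner}
\int\chi\big(|\n^2\phi|^2+\ip{\n\phi}{\n\Delta\phi}-\kappa|\n\phi|^2\big)\leq-\frac12\int\ip{\n\chi}{\n|\n\phi|^2}.
\end{equation}
Tensors carry the Hilbert--Schmidt norm. We integrate by parts only with sums of fields $\chi\n\phi$, where $\chi\in H^{1,2}\cap L^\infty$ and $\phi\in\cT$.

Suppose $\kappa\leq1$ and $\kappa(\diam X)^2\leq\Lambda$. With constants depending only on $N$ and $\Lambda$, we then have $m(B_R(x))\leq C(R/r)^Nm(B_r(x))$ for $r\leq R$, and a Poincar\'e inequality on all balls. By \cite{Stu96}, the kernel of the heat semigroup $h_\tau$ is bounded above and below, for all $\tau>0$, by expressions $C\,m(B_{\sqrt\tau}(x))^{-1}\exp(-c\,d(x,x')^2/\tau)$. We write
\[
J_r=(1-r^2\Delta)^{-1}=\int_0^\infty \exp(-\tau)\,h_{r^2\tau}\,d\tau .
\]
This operator maps bounded functions to Lipschitz functions. Fix $0\leq\vartheta\in C_c^\infty(0,1)$ with integral one, and set $S\phi=\int\vartheta(\tau)h_\tau\phi\,d\tau$. If $\phi$ is $1$-Lipschitz, then $S\phi\in\cT$ and
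\begin{equation}\label{eq-S}
|S\phi-\phi|+|\n S\phi|+|\Delta S\phi|\leq C_0(N,\Lambda).
\end{equation}
Indeed $|h_\tau\phi-\phi|\leq C\sqrt\tau$, $|\n h_\tau\phi|\leq\exp(\kappa\tau)$, and $\Delta S\phi=-\int\vartheta'(\tau)(h_\tau\phi-\phi)d\tau$. Given a base point $o$ and $0<\delta\leq1$, the \emph{standard weight} $\omega=\exp(-\delta\,S(d(o,\cdot))/C_0)$ therefore satisfies
\begin{equation}\label{eq-weight}
0<\omega\in\cT,\qquad|\n\omega|\leq\delta\omega,\qquad|\Delta\omega|\leq\delta\omega.
\end{equation}

\subsection{Convergence of functions on varying spaces}

Consider spaces as above converging in the pointed measured Gromov--Hausdorff sense, realised in a common proper metric space. We use weak and strong convergence of functions as in \cite{AH17}, and the following facts from \cite{AH17,AH18,ABS19}.
\begin{enumerate}
\item[(C1)] A sequence $\psi_k$ bounded in $BV$ on each ball has a subsequence converging strongly in $L^1_{loc}$ to some $\psi\in BV_{loc}$, and $|D\psi|$ is at most any weak limit of $|D\psi_k|$.
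\item[(C2)] If $\psi_k\to\psi$ with locally bounded $H^{1,2}$ norms, and $\phi_k\to\phi$ strongly in $H^{1,2}_{loc}$ with bounded Lipschitz constants, then $\ip{\n\psi_k}{\n\phi_k}\to\ip{\n\psi}{\n\phi}$ weakly in $L^2_{loc}$. The condition on $\phi_k$ holds if they converge with bounded Lipschitz constants and Laplacians. Every compactly supported Lipschitz $\phi$ has such approximations, uniformly convergent, with uniformly bounded supports, and nonnegative if $\phi$ is.
\item[(C3)] The heat kernels converge locally uniformly for $\tau>0$ \cite{AHT18}.
\end{enumerate}
Test functions on a limit space are transferred to the sequence by (C2) without further comment.

\subsection{Sets of finite perimeter}

The measure $\cH$ is obtained from covers by small balls with the gauge $m(B_r(x))/r$. Sets of finite $\cH$-measure are $m$-null. For a locally finite measure $\lambda$ put
\[
\Theta^*(\lambda,x)=\limsup_{r\to0}\frac{r\,\lambda(B_r(x))}{m(B_r(x))}.
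\]
The essential boundary $\partial^*E$ consists of the points where $E$ has neither density $0$ nor density $1$.
\begin{enumerate}
\item[(P1)] If $\Theta^*(\lambda,\cdot)>\eta$ on a Borel set $Z$, then $\cH(Z)\leq C\lambda(Z)/\eta$, by Vitali's covering lemma. Hence $\Theta^*(\lambda,\cdot)$ is finite $\cH$-a.e., and vanishes $\cH$-a.e.\ on each $\lambda$-null set.
\item[(P2)] For a set $E$ of finite perimeter, $\Per_E$ is asymptotically doubling and comparable to $\cH|_{\partial^*E}$ \cite{Amb02}. For $\Per_E$-a.e.\ $x$ we have $x\in\cR$, the blow-ups of $E$ at $x$ are half-spaces, and the rescaled perimeter measures converge to the perimeter measure of the half-space \cite{ABS19,BPS1}. For $\psi\in BV$ the coarea formula $|D\psi|=\int\Per_{\{\psi>c\}}dc$ holds.
\item[(P3)] Let $m=\cH^N$. Then $\cH$ is comparable to $\cH^{N-1}$, and $\Per_E=\cH^{N-1}|_{\partial^*E}$ \cite{ABS19,BPS1}. Up to an $\cH^{N-1}$-null set, $X\setminus\cR$ is the boundary $\partial X$ \cite{DPG18}. The boundary is $(N-1)$-rectifiable and has finite measure. At almost all of its points the tangent cone is a half-space, and the rescalings of $\cH^{N-1}|_{\partial X}$ converge to the boundary measure of that half-space \cite[Theorems 1.4 and 1.8]{BNS22}.
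\end{enumerate}

\subsection{Notation and admissible sequences}

For $u\in\cT$ with $|u|<1$ we set
\begin{gather*}
s=1-u^2,\qquad w=\e|\n u|,\qquad p=w-s,\qquad T=\e\n u\otimes\n u,\\
z=\e\artanh u,\qquad P=|\n z|^2-1,\qquad \rho=\frac{s^2}{\e},\qquad t=u-\frac{u^3}{3}.
\end{gather*}
Note that $|t|<\sigma/2$. The discrepancy is $\xi=(w^2-s^2)/(2\e)$. Direct computation gives
\begin{equation}\label{eq-ids}
\begin{gathered}
e=\frac{w^2+s^2}{2\e},\qquad\xi=|T|-e=e-\rho=\frac{\rho P}{2},\\
\n t=\rho\n z,\qquad T=\rho\n z\otimes\n z,\qquad\Delta z=\frac fs+\frac{2uP}{\e}.
\end{gathered}
\end{equation}
\emph{Rescaling by $r$} means replacing $(d,\e)$ by $(d/r,\e/r)$. It multiplies $e$, $f^2/\e$ and $\kappa$ by $r$, $r^3$ and $r^2$ respectively. For $r\leq1$ it preserves \eqref{eq-weight}.

For a sequence we write $\mu_k=e_km_k$ and $\alpha_k=\e_k^{-1}f_k^2m_k$, and we often drop the index $k$. The following class contains the blow-ups that we shall need.

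\begin{defn}
An \emph{admissible sequence} consists of compact pointed $\RCD(-\kappa_k,N)$ spaces $(X_k,o_k)$ converging to a possibly noncompact space $(X,o)$, numbers $1\geq\e_k\to0$, and functions $u_k\in\cT$ with $|u_k|<1$. We require that $\mu_k$ converges weakly to a measure $\mu$, that $\kappa_k\leq1/10$, and that for some $\Lambda$
\[
\kappa_k(\diam X_k)^2\leq\Lambda,\qquad(m_k+\mu_k+\alpha_k)(B_R(o_k))\leq\Lambda R^N\quad\text{for all }R\geq1.
\]
\end{defn}

We have $|\n t|\leq e$ and $s^2\leq2\e e$. So by (C1) we may also assume that
\begin{equation}\label{eq-phase}
u_k\to2\chi_E-1\ \text{ in }L^1_{loc},\qquad\text{where }\ \sigma\Per_E\leq\mu.
\end{equation}

It suffices to prove Theorem \ref{thm1} for admissible sequences. A fixed rescaling gives $\kappa\leq1/10$. Moreover, for $u\in D(\Delta)$ with $|u|\leq1$, the functions $(1-\eta)\int\vartheta(\tau)h_{\eta\tau}u\,d\tau\in\cT$ converge to $u$ in the graph norm of $\Delta$ as $\eta\to0$. So $e$, $\xi$ and $f^2$ converge in $L^1$.

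\section{An integral estimate of Modica type}\label{sec3}

In this section and the next, $X$ is a compact $\RCD(-\kappa,N)$ space, $\e\leq1$, and $u\in\cT$ satisfies $|u|<1$. For a weight $\omega$ satisfying \eqref{eq-weight} we put
\[
\cE=\int\omega e,\qquad\cW=\int\omega\Big(\frac{f^2}{\e}+\kappa^2e\Big).
\]
Modica's estimate is the inequality $p\leq0$, or equivalently $|T|\leq e$. We first bound its failure.

\begin{thm}\label{thm3.1}
There is an absolute constant $C$ such that
\[
\int\omega(p_+^2+p_+^4)\leq C\e^3\cW,\qquad\int\omega(|T|^2-e^2)_+\leq C(\sqrt{\cE\cW}+\cW).
\]
\end{thm}

\begin{proof}
After rescaling by $\e$, the first assertion follows if we show for $\e=1$ that
\begin{equation}\label{eq3.1}
\int\omega(p_+^2+p_+^4)\leq C\int\omega(f^2+\kappa^2w^2).
\end{equation}
On $\{p>0\}$ we have $w\geq\min s>0$, and we put $\nu=\n u/w$. Let $\psi=\omega p_+$ and apply \eqref{eq-Bochner} to $u$ with $\chi=\psi/w$. Since $|\n w|\leq|\n^2u|$, we get
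\[
-\int\ip{\n\psi}{\n w}\geq\int\psi\big(\ip{\nu}{\n\Delta u}-\kappa w\big).
\]
From $\Delta u=f-2us$ we compute
\[
\ip{\nu}{\n\Delta u}=(4u^2-2s)w+\ip{\nu}{\n f},\qquad\Delta s=4u^2s-2w^2-2uf.
\]
Subtracting the equation for $s$ gives
\begin{equation}\label{eq3.2}
\int\ip{\n\psi}{\n p}+\int\psi(4u^2+2w)p\leq\int f\big(\dv(\psi\nu)-2u\psi\big)+\kappa\int\psi w.
\end{equation}
On $\{p>0\}$ we have $4u^2+2w\geq2$, $p\leq w$, and $w\dv\nu=f+2up-\ip{\nu}{\n p}$. Hence on this set
\begin{equation}\label{eq3.3}
|\dv(\omega p^j\nu)|\leq\omega p^{j-1}\big((j+1)|\n p|+3p+|f|\big),\qquad j\geq1.
\end{equation}
Using $j=1$ in \eqref{eq3.2} we obtain
\[
\int\omega(|\n p_+|^2+2p_+^2)\leq\int\omega\big(p_+|\n p_+|+|f|(2|\n p_+|+5p_++|f|)+\kappa wp_+\big).
\]
By Young's inequality, $\int\omega(|\n p_+|^2+p_+^2)$ is bounded by the right side of \eqref{eq3.1}. Next, by \eqref{eq3.3} with $j=3$ and $|u|\leq1$,
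\[
\int\omega p_+^4\leq\int\omega p_+^3\ip{\nu}{\n u}\leq\int\omega p_+^2\big(4|\n p_+|+3p_++|f|\big).
\]
The Cauchy--Schwarz inequality completes the proof of \eqref{eq3.1}.

For general $\e$ we have
\begin{equation}\label{eq3.4}
|T|^2-e^2=\frac{p\,(w+s)(3w^2+s^2)}{4\e^2}.
\end{equation}
This is at most $8\e^{-2}(p_+s+p_+^4)$. Since $\int\omega s^2\leq2\e\cE$, the second assertion follows from the first.
\end{proof}

\section{The potential of the energy density}\label{sec4}

For a constant $\beta>0$ define
\[
\hat e=e+\beta,\quad V=J_1\hat e,\quad\ell=\log V,\quad y=|\n\ell|,\quad F=\n^2\ell+\frac TV.
\]
Then $V\geq\beta$, the functions $V$ and $\ell$ belong to $\cT$, and
\begin{equation}\label{eq-ell}
\Delta V=V-\hat e,\qquad\Delta\ell=1-\frac{\hat e}{V}-y^2.
\end{equation}

\begin{thm}\label{thm4.1}
Let $\omega$ satisfy \eqref{eq-weight} with $\kappa\leq\delta\leq1/10$. Then $\int\omega V\leq2\int\omega\hat e$, and with an absolute constant $C$,
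\begin{multline}\label{eq-main}
\int\omega\Big(V|F|^2+\big(\tfrac32-4\delta\big)\hat ey^2+\big(\tfrac12-2\delta\big)Vy^2+\frac{(e^2-|T|^2)_+}{V}\Big)\\
\leq(1+5\delta)\int\omega\hat e+\frac2\delta\cW+\frac C\beta\big(\sqrt{\cE\cW}+\cW\big).
\end{multline}
Moreover
\begin{equation}\label{eq-L4}
\int\omega y^4\leq C\int\omega(1+|F|^2).
\end{equation}
\end{thm}

\begin{proof}
Since $\int\omega V=\int\omega\hat e+\int V\Delta\omega$, we have $\int\omega V\leq(1-\delta)^{-1}\int\omega\hat e$. Put $j=\ip{\n\omega}{\n\ell}$. Inequality \eqref{eq-Bochner} for $\ell$ with $\chi=\omega V$ gives
\[
\int\omega V(|\n^2\ell|^2-\kappa y^2)\leq\int\Big(\frac12(\omega\Delta V+2Vj+V\Delta\omega)y^2+(\omega\Delta V+Vj)\Delta\ell\Big).
\]
The stress-energy identity
\[
\dv(TY-\hat eY)=f\ip{\n u}{Y}+\ip{T}{\n Y}-\hat e\dv Y,
\]
integrated with $Y=\omega\n\ell$, gives
\[
\int\omega\ip{T}{\n^2\ell}=\int\big(\hat e(\omega\Delta\ell+j)-T(\n\omega,\n\ell)-\omega f\ip{\n u}{\n\ell}\big).
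\]
Add twice this identity, and the term $\int\omega|T|^2/V$, to the inequality. By \eqref{eq-ell},
\begin{gather*}
\tfrac12y^2\Delta V+(\Delta V+2\hat e)\Delta\ell=V-\frac{\hat e^2}{V}-\tfrac12Vy^2-\tfrac32\hat ey^2,\\
Vy^2+V\Delta\ell+2\hat e=V+\hat e.
\end{gather*}
Therefore
\begin{equation}\label{eq4.1}
\int\omega\Big(V|F|^2+\tfrac32\hat ey^2+\tfrac12Vy^2+\frac{\hat e^2-|T|^2}{V}\Big)\leq\int\omega V+I,
\end{equation}
where
\[
I=\int\Big(\big(\kappa\omega+\tfrac12\Delta\omega\big)Vy^2+(V+\hat e)j-2T(\n\omega,\n\ell)-2\omega f\ip{\n u}{\n\ell}\Big).
\]
We have $|T|\leq2\hat e$, $2y\leq1+y^2$ and $2|f||\n u|y\leq\delta ey^2+2f^2/(\delta\e)$. So
\[
I\leq\delta\int\omega\big(2Vy^2+\tfrac72\hat ey^2+\tfrac12V+\tfrac52\hat e\big)+\frac2\delta\cW.
\]
Now \eqref{eq-main} follows from $\hat e\geq e$, $V\geq\beta$ and Theorem \ref{thm3.1}.

Finally, integrate $\dv(\omega y^2\n\ell)$. By \eqref{eq-ell} and $\n^2\ell\leq F$ we get $\int\omega y^4\leq\int\omega y^2(1+2|F|+\delta y)$, which implies \eqref{eq-L4}.
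\end{proof}

\begin{rem}
The derivation of \eqref{eq4.1} is also valid for $\beta=0$ when $e\not\equiv0$. With $\omega=1$, $\kappa=0$ and $f=0$ it gives \eqref{eq-model}.
\end{rem}

We shall also use the equation for $V$ tested with $\phi\chi(\ell)$, for Lipschitz $\phi$ and $\chi$:
\begin{equation}\label{eq-mass}
\int\phi\,\chi(\ell)\,\hat e=\int V\big(\phi\chi(\ell)+\phi\chi'(\ell)y^2+\chi(\ell)\ip{\n\phi}{\n\ell}\big).
\end{equation}

\section{Equipartition and the structure of the layers}\label{sec5}

Fix an admissible sequence, and let $\omega$ be the standard weight with $\delta=1/10$. Then $\cE$ and $\cW$ are bounded. We call a convergent sequence $\beta_k\in(0,1]$ \emph{allowed} if the right side of \eqref{eq-main} is bounded and the $V_k$ have a uniform positive lower bound on each ball $B_R=B_R(o_k)$. Constant sequences are allowed. For allowed $\beta_k$, Theorem \ref{thm4.1} gives
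\begin{equation}\label{eq-loc}
\int_{B_R}\big(V+|F|^2+Vy^2+ey^2\big)\leq C_R.
\end{equation}

\begin{lem}\label{lem-tight}
For allowed $\beta_k\to\beta$ we have $V_k\to\beta+J_1\mu$ strongly in $L^1_{loc}$, and
\[
\lim_{L\to\infty}\limsup_{k\to\infty}\mu_k\big(B_R\cap\{V+y>L\}\big)=0\quad\text{for every }R.
\]
\end{lem}

\begin{proof}
By \eqref{eq-loc}, $|\n V|=Vy$ is locally bounded in $L^1$. So (C1) gives compactness, and in particular local uniform integrability of $V_k$. The limit is identified by (C3) and the Gaussian bounds. In \eqref{eq-mass} take a cutoff $\phi$ for $B_R$, and let $\chi$ increase linearly from $0$ to $1$ on $[L,2L]$ and be constant on either side. Then
\[
\mu_k(B_R\cap\{\ell\geq2L\})\leq\int_{B_{R+1}\cap\{\ell>L\}}V(1+y)+\frac{C_R}{L}.
\]
This tends to zero with $1/L$, uniformly in $k$. The assertion about $y$ follows from \eqref{eq-loc}.
\end{proof}

\subsection{Equipartition}

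\begin{thm}\label{thm5.1}
Along an admissible sequence $\int\omega|\xi|\to0$. Moreover, for $0<\eta\leq1/2$,
\begin{gather}
\int_{\{s<\eta\}}\omega e\leq C(\eta+\e),\label{eq-tail}\\
\int_{\{s\geq\eta\}}\omega\big(P^2+\e^2(\Delta z)^2+\e^2|\n^2z|^2\big)=o(\e).\label{eq-flat}
\end{gather}
\end{thm}

\begin{proof}
Multiply $f=\e\Delta u+2us/\e$ by $\omega\gamma(u)$, where $\gamma=u\min\{s,\eta\}$, and integrate by parts. The expression $-\e\gamma'|\n u|^2+2us\gamma/\e$ is at least $e$ on $\{s<\eta\}$, and at least $-2\eta e$ elsewhere. Thus
\[
\int_{\{s<\eta\}}\omega e\leq2\eta\cE+\int\omega s(|f|+w)\leq2\eta\cE+\e\sqrt{2\cE\cW}+\e\cE,
\]
which is \eqref{eq-tail}.

Next we claim that $\int\omega p^2=o(\e)$. For $p_+$ this follows from Theorem \ref{thm3.1}. For $p_-$ take $\beta=1$. On $\{s\geq\eta,\ V\leq L\}$, formula \eqref{eq3.4} gives
\[
\frac{p_-^2}{\e}\leq\frac{p_-}{\e}\leq\frac{4\e L}{\eta^3}\cdot\frac{(e^2-|T|^2)_+}{V},
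\]
whose weighted integral tends to zero by \eqref{eq-main}. Elsewhere we use $p_-^2/\e\leq2e$. By \eqref{eq-tail}, Lemma \ref{lem-tight} and the decay of $\omega$, this contribution is arbitrarily small for small $\eta$ and large $L$. The claim follows. Since $|\xi|\leq|p|\sqrt{e/\e}$, we get $\int\omega|\xi|\to0$.

On $\{s\geq\eta\}$ we have $|P|\leq C_\eta(|p|+p_+^2)$. Put $B=|P|+\e|\Delta z|$. The claim, Theorem \ref{thm3.1} and \eqref{eq-ids} show that for every $\eta$
\begin{equation}\label{eq5.1}
\int_{\{s\geq\eta\}}\omega B^2=o(\e),\qquad\int_{\{s\geq\eta\}}\omega=O(\e).
\end{equation}
Now let $0\leq\gamma\in C_c^\infty(-1,1)$ and $\chi=\omega\gamma(u)$. By \eqref{eq-Bochner},
\[
\int\chi|\n^2z|^2\leq\int\Big(\tfrac12P\Delta\chi+\chi(\Delta z)^2+\ip{\n\chi}{\n z}\Delta z+\kappa\chi|\n z|^2\Big).
\]
The integrand is supported in a set $\{s\geq\eta'\}$, on which $\e|\n\chi||\n z|+\e^2|\Delta\chi|\leq C\omega(1+B)$. So $\e^2$ times the right side is at most $C\int_{\{s\geq\eta'\}}\omega(1+B)(B+\e^2)$. By \eqref{eq5.1} this is $o(\e)$.
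\end{proof}

\subsection{The gradient of the potential inside the layers}

Let $b_k=S\phi_k$, where the $\phi_k$ are any $1$-Lipschitz functions. By \eqref{eq-S} and \eqref{eq-Bochner} with $\chi=\omega$, the Hessians $\n^2b_k$ are locally bounded in $L^2$. Define
\begin{gather*}
G=|\n V|,\qquad q=\ip{\n z}{\n V},\qquad\zeta=\ip{\n z}{\n b},\\
a=q+t,\qquad A=G^2-q^2,\qquad Y=(\ell,a,A,\zeta)\in\R^4.
\end{gather*}
We regard $V$, $q=a-t$, $G^2=A+(a-t)^2$ and $y^2=G^2/V^2$ as functions of $(t,Y)$. The next result says that $Y$ is constant across each layer, while $t$ runs through an interval of length $\sigma$.

\begin{thm}\label{thm5.2}
Let $\beta_k$ be allowed. Along a subsequence there are probability measures $\pi_x$ on $\{A\geq0,\ |\zeta|\leq C_0\}\subset\R^4$ such that
\[
\int\phi\,\Psi(t,Y)\,d\mu_k\to\int\phi(x)\av{\Psi}\,d\mu(x),\qquad\av\Psi:=\frac1\sigma\int\!\!\int_{-\sigma/2}^{\sigma/2}\Psi(t,Y)\,dt\,d\pi_x(Y),
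\]
for all compactly supported continuous $\phi$ and bounded continuous $\Psi$. The same holds with $\rho\,m_k$ in place of $\mu_k$. In that case it suffices that $\Psi$ is continuous and $|\Psi(t,Y)|\leq C(1+|\n z|^2)$ along the sequence.
\end{thm}

\begin{proof}
Since $e-\rho=\rho P/2\to0$ in $L^1_{loc}$, the measures $\mu_k$ and $\rho\,m_k$ are interchangeable for bounded $\Psi$. For the same reason $|\n z|^2\to1$ in $L^1_{loc}(\rho\,m_k)$, which gives the uniform integrability needed for the last assertion.

By Lemma \ref{lem-tight} and \eqref{eq-tail}, the images of $\mu_k$ under $x\mapsto(x,t,Y)$ subconverge to a measure $\Pi$ on $X\times(-\sigma/2,\sigma/2)\times\R^4$ with first marginal $\mu$. Since $|\n z|\to1$, we have $A\geq0$ and $|\zeta|\leq C_0$ on its support. It remains to show that
\begin{equation}\label{eq5.2}
\int\phi\,\partial_t\Psi\,d\Pi=0
\end{equation}
for compactly supported Lipschitz $\phi$ and $\Psi\in C_c^\infty((-\sigma/2,\sigma/2)\times\R^4)$. Indeed $\Pi$ is then a product with $dt$, and we disintegrate it over $x$.

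Let $D_k$ be the set where $x\in\spt\phi$ and $(t,Y)\in\spt\Psi$. On $D_k$ the functions $1/s$, $V^{\pm1}$, $q$ and $G$ are bounded, so $m_k(D_k)=O(\e)$. The tensor
\begin{equation}\label{eq-Q}
Q=\n^2V+T=V(F+\n\ell\otimes\n\ell)
\end{equation}
is bounded in $L^2(D_k)$. Write $\partial=\ip{\n z}{\n\,\cdot\,}$. By \eqref{eq-ids},
\begin{align*}
\partial t&=\rho(1+P),\qquad\partial\ell=q/V,\\
\partial q&=-\rho(1+P)^2+Q(\n z,\n z)+\n^2z(\n z,\n V),\\
\partial G^2&=-2\rho(1+P)q+2Q(\n z,\n V),\\
\partial\zeta&=\n^2z(\n z,\n b)+\n^2b(\n z,\n z).
\end{align*}
The leading terms cancel in $\partial a$ and $\partial A$. Hence on $D_k$
\begin{multline*}
\big|\dv(\phi\Psi\n z)-\rho\,\phi\,\partial_t\Psi\big|\\
\leq C(1+|P|)\Big(1+|Q|+|\n^2b|+|\n^2z|+|\Delta z|+\frac{|P|}{\e}\Big),
\end{multline*}
and the left side vanishes off $D_k$. By \eqref{eq-flat}, the two factors have $L^2(D_k)$ norms $O(\e^{1/2})$ and $o(\e^{-1/2})$. Integrating gives \eqref{eq5.2}.
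\end{proof}

\section{Density bounds and rectifiability}\label{sec6}

\subsection{Density bounds}

\begin{thm}\label{thm6.1}
For an admissible sequence we have $\mu\ll\cH$, and $0<\Theta^*(\mu,x)<\infty$ for $\mu$-a.e.\ $x$. In particular $\mu$ is concentrated on a countable union of sets of finite $\cH$-measure, and $\mu\perp m$.
\end{thm}

\begin{proof}
\textbf{Upper bound.} Take $\beta=1$ and $\gamma=(1+y^2)^{-1/2}$. We have
\[
\dv(\gamma\n\ell)=\gamma\Delta\ell-\gamma^3(F-T/V)(\n\ell,\n\ell).
\]
Using \eqref{eq-ell}, $|T|=e+\xi$ and $\gamma-\gamma^3y^2=\gamma^3$, we get
\[
\frac{\gamma^3e}{V}\leq-\dv(\gamma\n\ell)+1+|F|+|\xi|.
\]
Let $\mu'$ be a weak limit of $\gamma^3V^{-1}\mu_k$, and let $g\in L^2_{loc}$ be a weak limit of $1+|F|$. By Lemma \ref{lem-tight}, $\mu\ll\mu'$. Cover a compact set $Z$ by finitely many balls $B_{r_i}(x_i)$ which meet it, and test with the maximum of the usual cutoffs for these balls. Since $|\gamma\n\ell|\leq1$, we obtain
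\[
\mu'(Z)\leq C\sum_i\frac{m(B_{r_i}(x_i))}{r_i}+\int_{\bigcup B_{2r_i}(x_i)}g.
\]
If $\cH(Z)=0$, both terms can be made arbitrarily small. So $\mu\ll\cH$, and $\Theta^*(\mu,\cdot)$ is finite $\mu$-a.e.\ by (P1).

\textbf{Lower bound.} Suppose that $\Theta^*(\mu,\cdot)=0$ on a set of positive $\mu$-measure. By Egorov's theorem there is a compact $Z$ with $\mu(Z)>0$ on which $r\mu(B_r(x))/m(B_r(x))\to0$ uniformly. By doubling,
\[
\lambda(r)=\sup_{x\in X}\frac{r\,\mu(Z\cap B_r(x))}{m(B_r(x))}
\]
tends to $0$ with $r$ and is at most $C(1+r)$. The Gaussian bound gives
\[
\sqrt\tau\,h_\tau(\mu|_Z)\leq C\sum_{i\geq0}2^{iN}\exp(-c4^i)\,\lambda(2^i\sqrt\tau).
\]
By dominated convergence,
\begin{equation}\label{eq6.1}
\sup_X\,rJ_r(\mu|_Z)\to0\qquad\text{as }r\to0.
\end{equation}

Fix $\eta\in(0,1/2)$. Choose a Lipschitz $\phi$ with $\chi_Z\leq\phi\leq1$, supported in the unit neighbourhood of $Z$, such that $\int_{X\setminus Z}\phi\,d\mu\leq\eta$. For $r\leq1$, rescale the sequence by $r$ and take $\beta=r$. The rescaled sequence is admissible for large $k$. In terms of the original data its energy measures are $r\mu_k$, and its potentials $V=r+rJ_re$ converge to $V^r=r+rJ_r\mu$.

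Apply \eqref{eq-main} to the rescaled sequence with the original weight. Now $\cE\leq Cr$ and $\cW\leq Cr^3$, so the right side is at most $Cr$. With $y$ measured in the rescaled metric, we find
\begin{equation}\label{eq6.2}
\int\omega y^2\,d\mu_k\leq C,\qquad\int\omega V(1+y^2)\leq Cr,
\end{equation}
where $C$ is independent of $r$ and $\eta$.

The mean of $(a-t)^2$ over $|t|<\sigma/2$ is at least $\sigma^2/12$. So Theorem \ref{thm5.2} gives $\av{y^2}\geq\frac{\sigma^2}{12}\av{V^{-2}}$. By \eqref{eq6.2}, along a subsequence,
\[
\limsup_k\int_{\{V\leq\eta\}}\phi\,d\mu_k\leq C\eta^2.
\]
For the remaining mass use \eqref{eq-mass}, with $\chi$ increasing linearly from $0$ to $1$ on $[2\log\eta,\log\eta]$. The rescaled gradient of $\phi$ is $O(r)$. Dividing by $r$ and using \eqref{eq6.2}, we get
\[
\limsup_k\int_{\{V\geq\eta\}}\phi\,d\mu_k\leq\frac1r\int_{\{V^r\geq\eta^2\}}\phi V^r+\frac{C}{|\log\eta|}+C_\phi r.
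\]
By \eqref{eq6.1}, for small $r$ we have $V^r\leq2rJ_r(\mu|_{X\setminus Z})$ on $\{V^r\geq\eta^2\}$. The first term on the right is then at most $2\int_{X\setminus Z}J_r\phi\,d\mu$, whose limit as $r\to0$ is at most $2\eta$. Altogether
\[
\mu(Z)\leq C\eta^2+2\eta+C/|\log\eta|.
\]
This is a contradiction for small $\eta$. The last assertions of the theorem follow from (P1).
\end{proof}

\subsection{Blow-ups}\label{sec-blow}

From now until the end of this section, $X$ is compact, as in Theorem \ref{thm1}. Pass to a subsequence so that $\alpha_k\to\alpha$ weakly. By (P1) and Theorem \ref{thm6.1}, $\Theta^*(\mu+\alpha,x)<\infty$ for $\mu$-a.e.\ $x$. Fix such a point, base points $o_k\to x$, and radii $r_j\to0$.

Rescale by $r_j$ and divide the reference measures by $m(B_{r_j}(x))$. For each $j$ this gives a sequence $X^j_k\to X^j$ with limit energy measure
\[
\mu^j=\frac{r_j\,\mu}{m(B_{r_j}(x))}.
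\]
By doubling and the choice of $x$, this sequence is admissible for $k$ large depending on $j$, with $\Lambda$ independent of $j$. Also $\alpha^j_k(B_R)\leq Cr_j^2R^N$ for $R\geq1$. Suppose $(X^j,\mu^j)\to(X^\infty,\mu^\infty)$. If $k(j)$ grows fast enough, the diagonal sequence $X^j_{k(j)}$ is admissible with limit $(X^\infty,\mu^\infty)$, and its limit phase is a blow-up of $E$. After reindexing it satisfies
\begin{equation}\label{eq-small}
\kappa_k^2+\sup_{R\geq1}R^{-N}\alpha_k(B_R)\to0.
\end{equation}

\subsection{Rectifiability}

\begin{thm}\label{thm6.2}
There are countably many sets of finite perimeter $E_i$ with $\mu(\cR\setminus\bigcup_i\partial^*E_i)=0$.
\end{thm}

\begin{proof}
Choose a countable family which maximises $\mu(\bigcup_i\partial^*E_i)$, and put
\[
Z=\{0<\Theta^*(\mu,\cdot)<\infty\}\setminus\bigcup_i\partial^*E_i.
\]
For every set $E'$ of finite perimeter $\mu(Z\cap\partial^*E')=0$, and so $\cH(Z\cap\partial^*E')=0$ by (P1). By (P2),
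\begin{equation}\label{eq6.3}
|D\psi|(Z)=0\qquad\text{for all }\psi\in BV(X).
\end{equation}
Suppose $\mu(Z\cap\cR)>0$. By (P1) we can blow up at a point $x\in Z\cap\cR$ with $\Theta^*(\mu|_{X\setminus Z},x)=0$. Choose the radii so that $X^\infty=\R^l$ and $\mu^\infty\neq0$.

Fix a coordinate $x_i$ on $\R^l$. Choose $1$-Lipschitz functions on $X^j$ converging to $x_i$, and $1$-Lipschitz functions on $X^j_k$ converging to these. Let $b$ be obtained by applying $S$ to the latter. On $X^j_k$ take $\beta=1$ and consider $\psi^j_k=\ip{\n\ell}{\n b}$. Then
\[
|\n\psi^j_k|\leq Ce+g^j_k,\qquad g^j_k=C|F|+y|\n^2b|.
\]
By \eqref{eq-main} and \eqref{eq-L4}, $\psi^j_k$ and $g^j_k$ are bounded in $L^{4/3}(B_R)$ for each $R$, uniformly in $j$ and in large $k$. Letting $k\to\infty$ along a subsequence and using (C1), we obtain $\psi^j\in BV(X^j)$ with $|D\psi^j|\leq C\mu^j+g^jm^j$. By \eqref{eq6.3} this improves to
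\[
|D\psi^j|\leq C\mu^j|_{X\setminus Z}+g^jm^j.
\]
The first term tends to zero on bounded sets as $j\to\infty$. Hence $\psi^j$ subconverges to a function $\psi\in W^{1,4/3}_{loc}(\R^l)$.

Along a diagonal sequence, $\ell$ converges to some $\ell^\infty$ and $b\to Sx_i=x_i$. So $\psi=\partial_i\ell^\infty$ by (C2). We can do this for all $i$ at once, and conclude that $\Delta\ell^\infty\in L^1_{loc}$. Now pass to the limit in
\[
\frac eV=1-\frac1V-y^2-\Delta\ell.
\]
Since $y^2$ is locally bounded in $L^2$, the limit of $V^{-1}\mu_k$ along the diagonal is absolutely continuous with respect to Lebesgue measure. By Lemma \ref{lem-tight}, so is $\mu^\infty$. But $\mu^\infty$ is singular by Theorem \ref{thm6.1}. Thus $\mu^\infty=0$, a contradiction.
\end{proof}

\section{Integer multiplicity}\label{sec7}

Integrality rests on the following statement about flat limits.

\begin{thm}\label{thm7.1}
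Consider an admissible sequence satisfying \eqref{eq-small}. Suppose that $X$ is $\R^l$ or the half-space $\{x_1\geq0\}\subset\R^l$, with Lebesgue measure, and that $\mu=\Theta\,\cH^{l-1}|_{\{x_1=0\}}$ for a constant $\Theta>0$. Then $\Theta/\sigma$ is an integer. When $X=\R^l$, this integer is odd if and only if the limit of $u_k$ takes different values on the two sides of $\{x_1=0\}$.
\end{thm}

We first deduce the main results from it.

\begin{proof}[Proof of Theorem \ref{thm1}]
Parts (i) and (ii) are contained in Theorems \ref{thm5.1} and \ref{thm6.1}.

For (iii), take the sets of Theorem \ref{thm6.2} and include $E$ as the first of them. By (ii) and (P2), $\mu|_{\partial^*E_i}=\Theta\Per_{E_i}$ for a function $\Theta$. For $\mu$-a.e.\ $x\in\partial^*E_i$ we have $\Theta(x)>0$, the point $x$ is a Lebesgue point of $\Theta$, and the rest of $\mu$ has zero upper density at $x$. By (P2) and Section \ref{sec-blow}, a blow-up at $x$ then satisfies the hypotheses of Theorem \ref{thm7.1} with the constant $\Theta(x)$, after multiplying all measures by a fixed factor. Hence $\Theta(x)/\sigma$ is a positive integer.

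At almost every point of $\partial^*E$ the blow-up of $E$ is a half-space, so the integer is odd. Off $\partial^*E$ the blow-up of $E$ is trivial, so it is even. By \eqref{eq-phase}, $\Theta>0$ at $\cH$-a.e.\ point of $\partial^*E$. Making the sets $\partial^*E_i$ disjoint and splitting them according to the value of $\Theta$ gives (iii).

For (iv), by (P3) it remains to treat $\mu|_{\partial X}$, which has a density with respect to $c\,\cH^{N-1}|_{\partial X}$. The same argument applies, with (P3) in place of (P2) and the half-space case of Theorem \ref{thm7.1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corr1}]
Here $f=\e\partial_\tau u$. For positive Lipschitz $\phi$,
\[
\frac{d}{d\tau}\int\phi e=-\int\Big(\phi\frac{f^2}{\e}+f\ip{\n u}{\n\phi}\Big)\leq\int\frac{|\n\phi|^2}{2\phi}\,e.
\]
Taking $\phi=1$ bounds the energy and $\int_0^\infty\!\int f^2/\e$. Helly's theorem, applied to countably many $\phi$, then gives a subsequence along which the energy measures converge for all $\tau$. Since $|\partial_\tau t|\leq\sqrt{2e}\,|f|/\sqrt\e$, the functions $t$ are equicontinuous in time with values in $L^1$. So by (C1) we may assume that $u_k(\cdot,\tau)$ also converges for all $\tau$. By Fatou's lemma, for a.e.\ $\tau$ a further subsequence satisfies \eqref{eq-bound}, and Theorem \ref{thm1} applies.
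\end{proof}

\begin{proof}[Proof of Theorem \ref{thm7.1}]
By \eqref{eq-phase} the limit of $u_k$ is a constant $u_\pm\in\{-1,1\}$ on $\{\pm x_1>0\}$. In the half-space case we put $u_-=u_+$.

By \eqref{eq-small} we can let $\beta_k\to0$ so slowly that the last two terms of \eqref{eq-main} tend to zero for the standard weight of each $\delta$. Since $\mu\neq0$, the Gaussian lower bound shows that $\beta_k$ is allowed. By Lemma \ref{lem-tight},
\[
V_k\to V_\infty=c\exp(-|x_1|),
\]
where $c=\Theta/2$ for $\R^l$ and $c=\Theta$ for the half-space. Apply Theorem \ref{thm5.2}, choosing $b_k\to x_1$ when $X=\R^l$.

\textbf{Step 1: convergence away from the interface.} Let $\phi\geq0$ be a test function supported away from $\{x_1=0\}$. There $\hat e\to0$ in $L^1$, and $\log V_\infty$ is locally affine with unit gradient. By \eqref{eq-ell} and (C2),
\[
\int\phi y^2=\int\phi\Big(1-\frac{\hat e}{V}\Big)+\int\ip{\n\phi}{\n\ell}\to\int\phi.
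\]
Also $\liminf\int\phi y\geq\int\phi$ by (C1). Hence $\int\phi(y-1)^2\to0$.

\textbf{Step 2: jump relations.} Let $g=g(t,\ell,G^2)$ be smooth, with compact support in $[-\sigma/2,\sigma/2]\times\R\times[0,\infty)$. A dot denotes the derivative in $t$ at fixed $Y$, so that $\dot q=-1$ and $\dot g=g_t-2qg_{G^2}$. By \eqref{eq-ids} and \eqref{eq-Q},
\[
\n g=\dot g\,\rho\,\n z+O(1+|F|).
\]
It follows that
\begin{align*}
\dv(g\n V)&=\rho\,(\dot gq-g)+O(1+|F|+|\xi|),\\
\dv(g\n b)&=\rho\,\dot g\,\zeta+O(1+|F|).
\end{align*}
We pass to the limit against compactly supported Lipschitz functions, which need not vanish on $\{x_1=0\}$. The main terms converge by Theorem \ref{thm5.2}, and the error terms subconverge to functions in $L^2_{loc}$. By Step 1, \eqref{eq-phase} and (C2), the left sides converge to $\dv(g_\infty\n V_\infty)$ and, when $X=\R^l$, to $\partial_1g_\infty$. Here $g_\infty=g(u_\pm\sigma/2,\log V_\infty,V_\infty^2)$ on $\{\pm x_1>0\}$.

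Put $g_\pm=g(u_\pm\sigma/2,\log c,c^2)$. Comparing the parts carried by $\{x_1=0\}$, we find for $\mu$-a.e.\ $x$
\begin{align}
\Big\langle\frac{d}{dt}(gq)\Big\rangle_x&=-\frac{g_++g_-}{2},\label{eq-J1}\\
\Theta\,\Big\langle\frac{d}{dt}(g\zeta)\Big\rangle_x&=g_+-g_-\qquad\text{if }X=\R^l.\label{eq-J2}
\end{align}
By separability the exceptional set may be taken independent of $g$.

\textbf{Step 3: the tangential gradient.} By \eqref{eq-loc}, $\av{y^2}<\infty$ for $\mu$-a.e.\ $x$. Let $\chi$ be a smooth cutoff equal to $1$ near $0$. Take $g=\gamma(\ell)\chi(G^2/L)$ in \eqref{eq-J1} and let $L\to\infty$. Since $q^2\leq G^2$, dominated convergence gives $\av{\gamma(\ell)}=\gamma(\log c)$ for all $\gamma\in C_c^\infty(\R)$. So $V=c$ holds $\pi_x$-a.e., and $\av{G^2}<\infty$.

The same cutoff now extends \eqref{eq-J1} and \eqref{eq-J2} to smooth $g(t,G^2)$ with $|g|\leq C(1+G^2)$ and bounded first derivatives. For $g=G^2$ we get $\av{G^2+2q^2}=c^2$, that is,
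\begin{equation}\label{eq7.1}
\av{y^2}=\frac13+\frac{2}{3c^2}\av A.
\end{equation}
Let $k\to\infty$ in \eqref{eq-main}, with the standard weight for a given $\delta$. By Step 1 and lower semicontinuity,
\[
\big(\tfrac32-4\delta\big)\int\omega\av{y^2}\,d\mu+\big(\tfrac12-2\delta\big)\int\omega V_\infty\leq(1+5\delta)\int\omega\,d\mu.
\]
The limit weight satisfies $\omega(x_1,x')\geq\exp(-\delta|x_1|)\,\omega(0,x')$, so $\int\omega V_\infty\geq(1+\delta)^{-1}\int\omega\,d\mu$. When we insert \eqref{eq7.1}, the leading constants cancel, because $\frac32\cdot\frac13+\frac12=1$. What remains is
\[
\int\omega\av A\,d\mu\leq Cc^2\delta\int\omega\,d\mu.
\]
Since $\delta$ is arbitrary, the $\mu$-essential infimum of $\av A$ is zero.

\textbf{Step 4: conclusion.} Use \eqref{eq-J1} with $g^{(1)}$ and \eqref{eq-J2} with $g^{(2)}$, where
\[
g^{(1)}=\sin\frac{\pi t}{\sigma}\cdot\frac1G\sin\frac{\pi G}{\sigma},\qquad g^{(2)}=\sin\frac{\pi t}{\sigma}\cos\frac{\pi G}{\sigma}.
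\]
These are smooth in $(t,G^2)$, and bounded with their first derivatives. When $A=0$ we have $G=|q|$, so
\[
g^{(1)}q=\sin\frac{\pi t}{\sigma}\sin\frac{\pi(a-t)}{\sigma},\qquad g^{(2)}=\sin\frac{\pi t}{\sigma}\cos\frac{\pi(a-t)}{\sigma}.
\]
Both expressions are $\sigma$-periodic in $t$. In general $g^{(1)}q$ and $g^{(2)}$ are Lipschitz functions of $(q,\sqrt A)\in\R^2$. So their values at $t=\sigma/2$ and $t=-\sigma/2$ differ by at most $C\sqrt A$.

Integrating first in $t$, we see that the left sides of \eqref{eq-J1} and \eqref{eq-J2} are bounded in absolute value by $C\av A^{1/2}$. The right sides do not depend on $x$, so they vanish by Step 3. This means that
\[
(u_++u_-)\sin\frac{\pi c}{\sigma}=0,\qquad(u_+-u_-)\cos\frac{\pi c}{\sigma}=0.
\]
If $u_+=u_-$, then $c/\sigma$ is an integer. So $\Theta/\sigma$ is an integer for the half-space, and an even integer for $\R^l$. If $u_+\neq u_-$, then $\Theta/\sigma=2c/\sigma$ is odd.
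\end{proof}

\section{Solutions of the Allen--Cahn equation}\label{sec8}

Let $u$ be a nonconstant solution of $f=0$ with $|u|\leq1$ on a compact $\RCD(-\kappa,N)$ space. Then $u\in\cT$. The functions $1\pm u$ are nonnegative supersolutions of $-\Delta+2\e^{-2}$, so $|u|<1$ by positivity of the resolvent kernel. Since $\int us=0$, the function $u$ has a zero. We need a pointwise gradient bound, which for $\kappa=0$ is Modica's estimate.

\begin{lem}\label{lem-Modica}
For small $\e$ we have $2P/\e\leq\kappa|z|+C\e$. The constant and the smallness depend only on $\kappa$ and an upper bound for the diameter.
\end{lem}

\begin{proof}
Let $\mathcal L=\frac{1}{2\rho}\dv(\rho\n\,\cdot\,)$. We have $\Delta z=2uP/\e$ and $\n\rho=-4u\rho\n z/\e$. So \eqref{eq-Bochner} for $z$, with $\chi$ a multiple of $\rho$, gives in the weak sense
\[
\mathcal LP\geq(1+P)\Big(\frac{2sP}{\e^2}-\kappa\Big).
\]
The barrier $B=\e^2(1+\frac12\log\cosh(z/\e))$ satisfies $\e^2\leq B\leq\e^2+\e|z|/2$ and
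\[
\mathcal LB=(1+P)\Big(\frac s4-u^2\Big)+\frac{u^2P}{2}.
\]
For a constant $\lambda\geq0$, it follows that on $\{P>\lambda B\}$
\[
\mathcal L(P-\lambda B)\geq(1+P)\Big(\frac{2s}{\e^2}(P-\lambda B)+\lambda\Big(1-\frac{P}{2(1+P)}\Big)-\kappa\Big).
\]
For $\lambda=2\kappa$ the right side is positive, and testing with $\rho(P-\lambda B)_+$ gives $P\leq2\kappa B$. Since $z$ has a zero, this bounds $\sup|z|$, and so $P\leq C\e$. The right side is then positive already for $\lambda=\kappa(1+C\e)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $U$ be the function of $z$ with $U=0$ at $z=0$ and $dU/dz=2t/\sigma$. Then $|U-|z||\leq C\e$. Since $0\leq2ut/\sigma\leq1$, Lemma \ref{lem-Modica} gives
\begin{equation}\label{eq8.1}
\Delta U=\frac2\sigma\Big(\e|\n u|^2+\frac{2utP}{\e}\Big)\leq\frac2\sigma\e|\n u|^2+\kappa|z|+C\e.
\end{equation}
Along a subsequence, $U_k$ converges uniformly to a $1$-Lipschitz function $U_\infty\geq0$ which has a zero. By (C2) and Theorem \ref{thm1}(i),
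\[
\Delta U_\infty\leq\kappa U_\infty m+\frac2\sigma\mu.
\]
We show that $U_\infty=d_\Sigma$; no further subsequence is then needed.

On compact subsets of $\{U_\infty>0\}$ the energy is exponentially small, so $\Sigma\subset\{U_\infty=0\}$. Next we claim that $\{U_\infty=0\}$ has empty interior. Since $\int\Delta U=0$, inequality \eqref{eq8.1} gives $\int|\Delta U|\leq C$ and $\int ut|P|\leq C\e$. As $|u|\to1$ in measure, it follows that $|\n U|\to1$ in measure. But if $U_\infty=0$ on the support of a Lipschitz $\phi\geq0$, then
\[
\int\phi|\n U|^2=-\int U\big(\phi\Delta U+\ip{\n\phi}{\n U}\big)\to0.
\]
This proves the claim. On $X\setminus\Sigma$ we have $\Delta U_\infty\leq\kappa U_\infty$. The weak Harnack inequality, which holds under doubling and Poincar\'e, now gives $U_\infty>0$ there. Hence $\Sigma=\{U_\infty=0\}$ is nonempty, and $U_\infty\leq d_\Sigma$.

For the reverse inequality let $x_k\to x$, $0<R<d_\Sigma(x)$ and $0<\gamma<2$. On $B_R(x_k)$ we have
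\[
\e^2\Delta s=s(4u^2-2s|\n z|^2)\geq(4-o(1))s.
\]
Test this with $s\psi^2$, where $\psi=\exp(\gamma(R-d_k(x_k,\cdot))_+/\e)-1$. We get
\[
(4-o(1))\int s^2\psi^2\leq\e^2\int s^2|\n\psi|^2\leq\gamma^2\int s^2(\psi+1)^2,
\]
so $\int s^2\psi^2$ is bounded. Since $s\geq\exp(-2|z|/\e)$, this forces $2U_\infty(x)\geq\gamma R$. Therefore $U_\infty=d_\Sigma$.

In particular, the zeros of $u_k$ accumulate only on $\Sigma$. Conversely, suppose that along a subsequence $u_k$ has no zero in a ball of fixed radius about a point of $\Sigma$. Then $t$ has a fixed sign on that ball along a further subsequence. This contradicts Theorem \ref{thm5.2}, according to which $t$ is uniformly distributed on $(-\sigma/2,\sigma/2)$ in the limit.
\end{proof}

\end{document}
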